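\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theor}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{question}[equation]{Question}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\newcommand{\M}[1]{\overline{\mathcal M}_{0,#1}}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}^\infty}

\begin{document}
\begin{abstract}
Let $\M n$ be the moduli space of stable rational curves with $n\geq 4$ marked points. It is known to be formal over $\mathbb Q$, and over $\F_p$ for $p\geq n-1$. We show that its singular cochain algebra is formal over a commutative ring if and only if $(n-4)!$ is invertible in this ring. In particular, $\M n$ is not formal over $\Z$ for $n\geq 6$. Whenever formality fails over a field, the free loop space homology of $\M n$ differs from the Hochschild cohomology of $H^*(\M n)$, even as a graded vector space. The obstruction comes from the circle action and the constant loops. To evaluate it, we need a vanishing result for the Hochschild homology of monomial algebras, which is proved in the Appendix.
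\end{abstract}
\title{\bf Formality for moduli spaces of stable rational curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $\M n$, $n\geq 4$, be the Deligne-Mumford space of stable complex curves of genus $0$ with $n$ marked points. It is a simply connected smooth projective variety of dimension $d=n-3$. In 1992, Keel~\cite{Keel} computed its integral cohomology ring, which is torsion free and generated in degree $2$. Dotsenko~\cite{Dotsenko} proved that this ring is Koszul.

To read off the homology of the loop spaces of $\M n$ from this ring, one wants $\M n$ to be formal (Definition~\ref{def formal}). Over $\mathbb Q$, this is a case of the theorem of Deligne, Griffiths, Morgan and Sullivan~\cite{DGMS}. Over $\F_p$, the Galois weights of Cirici and Horel~\cite{CH} give formality for $p\geq n-1$, and Dotsenko used this to estimate the modulo $p$ Betti numbers of the free loop space. These works leave open the smaller primes.
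\begin{question}\label{question}
Over which rings is $\M n$ formal? Is it formal over $\Z$?
\end{question}
The known examples suggest no answer. Complex projective spaces are formal over $\Z$~\cite{BB}. On the other hand, Ekedahl~\cite{Ekedahl} constructed smooth projective surfaces with non zero Massey products modulo $p$, and Salvatore~\cite{Salvatore} showed that the configuration space of four points in the plane is not formal over $\F_2$. These last spaces have cohomology in odd degrees. The space $\M n$ has none, so all its triple Massey products vanish. To our knowledge, no case where $\M n$ is not formal was known.

In this paper, we answer Question~\ref{question} completely (Corollary~\ref{main}):
\begin{center}
{\em $\M n$ is formal over a commutative ring $\Bbbk$\\ if and only if $(n-4)!$ is invertible in $\Bbbk$.}
\end{center}
So over a field of characteristic $p>0$, the space $\M n$ is formal exactly when $n\leq p+3$. The same inequality decides whether the chain algebra of its based loop space is formal (Corollary~\ref{based}), and whether its Chas-Sullivan algebra is the Hochschild cohomology of its cohomology ring (Corollary~\ref{free}).

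The positive half (Theorem~\ref{positive}) is a sharp form of the weight argument of~\cite{CH,DCH}. The main result is the negative half (Theorem~\ref{negative}).

How can formality fail when the cohomology is so simple?

By a theorem of Jones~\cite{Jones}, the circle equivariant cohomology of the free loop space of a formal space depends only on its cohomology ring. The restriction to constant loops, however, involves Steenrod operations. For $S^2$ over $\F_2$, this phenomenon was found by Menichi~\cite{Menichi} and studied further by McGowan, Naef and O'Callaghan~\cite{MNO}. It does not prevent $S^2$ from being formal. We show that it nevertheless imposes conditions on the cohomology ring of any formal space (Propositions~\ref{criterion odd} and~\ref{criterion two}). We then prove that $H^*(\M{p+4};\F_p)$ violates these conditions.

\section{The cohomology of $\M n$ and change of rings.}
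In this section, we recall the facts on $\M n$ that we need, and we check that formality is preserved by extension of scalars.

Let $T$ be a set of marked points such that $T$ and its complement have at least two elements. Denote by $D_T\in H^2(\M n)$ the class of the divisor of curves with a node separating $T$ from its complement. By~\cite{Keel}, the ring $H^*(\M n;\Z)$ is a free abelian group, it is generated by the $D_T$, and the following relations hold.

$\bullet$ $D_TD_{T'}=0$ unless $T$ and $T'$ are nested, are disjoint, or cover all the marked points.

$\bullet$ Let $i,j,k,l$ be four marked points. The sum of the $D_T$ with $i,j\in T$ and $k,l\notin T$ is the pull-back of the class of a point by the map $\M n\rightarrow\M4=S^2$ which remembers these four points.

If $T$ has two elements, the divisor is $\M{n-1}$ and $D_T$ restricts on it to $-\psi$, where $\psi$ is the cotangent class at the node. Since $\int_{\M{n-1}}\psi^{n-4}=1$, we have
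\begin{equation}\label{top power}
\int_{\M n}D_T^{\,n-3}=\pm1\quad\text{for }|T|=2.
\end{equation}
Finally, the forgetful map $\M{n+1}\rightarrow\M n$ has a section.

\begin{defin}\label{def formal}
A space $X$ is {\it formal} over a commutative ring $\Bbbk$ if its singular cochain algebra $S^*(X;\Bbbk)$ and $H^*(X;\Bbbk)$ are connected by a zigzag of quasi-isomorphisms of associative differential graded $\Bbbk$-algebras.
\end{defin}
\begin{lem}\label{change}
Let $\Bbbk\rightarrow\Bbbk'$ be a morphism of commutative rings. If $\M n$ is formal over $\Bbbk$, then it is formal over $\Bbbk'$.
\end{lem}
\begin{proof}
Replace the singular cochains by the cochains of a finite triangulation. Both this algebra and the cohomology are bounded complexes of free $\Bbbk$-modules. So it suffices to apply the derived functor of $-\otimes_\Bbbk\Bbbk'$.
\end{proof}

\section{Formality when $(n-4)!$ is invertible.}
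In this section, we prove the positive half. The use of Galois automorphisms follows~\cite{CH,DCH}, and the use of the grading derivation goes back to Kaledin~\cite{Kaledin}; see also~\cite{Emprin}.
\begin{theor}\label{positive}
The space $\M n$ is formal over $\Z[1/(n-4)!]$.
\end{theor}
Since the cohomology is free, homotopy transfer gives a minimal $A_\infty$-structure on $\widetilde H^*(\M n;\Z)$. The dual of its bar construction is a tensor algebra $(TV,D)$, where $V=V_1\oplus\dots\oplus V_d$ and $V_j$ is $H_{2j}(\M n;\Z)$ placed in lower degree $2j-1$. Since $V$ is concentrated in odd degrees,
$$D=D_0+D_1+\cdots,\qquad D_r(V)\subset V^{\otimes(2r+2)}.$$
The part $D_0$ is dual to the cup product. If $(TV\otimes\Bbbk,D)$ is isomorphic to $(TV\otimes\Bbbk,D_0)$, then $\M n$ is formal over $\Bbbk$.

Let $E_0$ be the derivation of $TV$ which multiplies $V_j$ by $j$. Counting degrees, we see that
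\begin{equation}\label{Euler}
[E_0,D_r]=rD_r,\qquad\text{and}\qquad D_r=0\text{ for }r>d-2\text{ and }r\geq1.
\end{equation}
\begin{lem}\label{Galois}
Let $p$ be a prime and $m\geq1$. After conjugating $D$ by an automorphism of $TV\otimes\Z/p^m$ which is the identity on indecomposables, we have $D_r=0$ for all $r$ not divisible by $p-1$.
\end{lem}
\begin{proof}
The variety $\M n$ and its boundary divisors are defined over $\mathbb Q$. So $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts by homotopy equivalences on the profinite completion of $\M n$~\cite{Sullivan}, and it acts on $H^2(\M n;\Z/p^m)$ through the cyclotomic character or its inverse. Therefore $(TV\otimes\Z/p^m,D)$ has an automorphism $f$ which acts on the indecomposables $V_j$ by $q^j$, where $q$ reduces to a generator of $\F_p^\times$.

The automorphism group of $TV\otimes\Z/p^m$ is finite. Replacing $f$ by $f^{p^N}$, we can suppose that the order of $f$ is prime to $p$. This does not change $q$ modulo $p$. By averaging, the projection of the augmentation ideal onto the indecomposables has a section commuting with $f$. Take its image as new generators. Then $fD=Df$ gives $(q^r-1)D_r=0$, and $q^r-1$ is a unit unless $p-1$ divides $r$.
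\end{proof}
\begin{proof}[Proof of Theorem~\ref{positive}]
We work over $\Z'=\Z[1/(d-1)!]$. Let $1\leq r\leq d-2$ and suppose that $D_1=\dots=D_{r-1}=0$.

Let $p\geq d$ be a prime and $m\geq 1$. By Lemma~\ref{Galois} and~(\ref{Euler}), $D$ is conjugate to $D_0$ modulo $p^m$. Conjugating $E_0$, we obtain a derivation $E_0+E_1+\cdots$ which commutes with $D$ modulo $p^m$, where $E_s(V)\subset V^{\otimes(2s+1)}$. The component of this relation in word length $2r+2$ is $rD_r\equiv[D_0,E_r]$.

Now $r$ is invertible in $\Z'$. So the class of $D_r$ in the cokernel of $[D_0,-]$ is divisible by all the powers of all the primes of $\Z'$. This cokernel is a finitely generated $\Z'$-module. Hence $D_r=[D_0,G]$ for a derivation $G$ of degree $0$ with $G(V)\subset V^{\otimes(2r+1)}$. Conjugation by the automorphism $v\mapsto v+G(v)$ removes $D_r$ and does not change the previous components. We conclude by induction on $r$.
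\end{proof}

\section{Constant loops in $\CP$ and in $S^2$.}
In this section, we give two necessary conditions for a space to be formal. From now on, $\Bbbk$ is a field of characteristic $p>0$.

Let $A$ be a cochain algebra. Denote by $\C(A)$ its normalized Hochschild chain complex. It is spanned by the tensors $a_0[a_1|\cdots|a_m]$, to which we give the upper degree $|a_0|+\dots+|a_m|-m$. The differential $b$ has degree $+1$ and Connes' operator $B$ has degree $-1$. So $\C(A)$ is a mixed complex.

For a mixed complex $C$, denote by $H^*_{S^1}(C)$ the cohomology of $(C[[u]],b+uB)$, where $u$ has degree $2$. We have the exact sequence
\begin{equation}\label{Gysin}
H^{m-2}_{S^1}(C)\buildrel{u}\over\longrightarrow H^m_{S^1}(C)\longrightarrow H^m(C).
\end{equation}
Denote by $LX$ the free loop space of $X$, by $s:X\rightarrow LX$ the inclusion of the constant loops, and by $\Delta:H_*(LX)\rightarrow H_{*+1}(LX)$ the operator given by the circle action.
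\begin{theor}[\cite{Jones,Ungheretti}]\label{Jones}
Let $X$ be a simply connected space with homology of finite type. There are natural isomorphisms
$$H^*\C(S^*(X))\cong H^*(LX),\qquad H^*_{S^1}\C(S^*(X))\cong H^*_{S^1}(LX).$$
The first one takes $B$ to the dual of $\Delta$, and the second one is $\Bbbk[u]$-linear.
\end{theor}
These isomorphisms are induced by the canonical map of $E_\infty$-algebras from the tensor $S^*(X)\otimes S^1$ to $S^*(LX)$. In particular, for a product of two spaces, the shuffle product corresponds to the cross product (see also~\cite{NT}).

\begin{proposition}\label{criterion odd}
Suppose that $p$ is odd. Let $X$ be a simply connected space with homology of finite type, formal over $\Bbbk$. Let $x\in H^2(X)$ come from an integral class. If all the elements in the image of
$$H^{4p}_{S^1}\C(\Bbbk[x])\longrightarrow H^{4p}_{S^1}\C(H^*(X))$$
are divisible by $u^p$, then $x^{p+1}=0$.
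\end{proposition}
Here $\Bbbk[x]$ is the polynomial algebra on a generator of degree $2$. The next lemma is a form of Steenrod's construction of the reduced powers.
\begin{lem}\label{xi}
For $p$ odd, there is a class $\xi\in H^{2p}_{S^1}(L\CP)$ such that $s^*\xi=x^p-u^{p-1}x$ in $H^*(\CP)[u]$.
\end{lem}
\begin{proof}
Let $\mu_p\subset S^1$ be the subgroup of order $p$ and let $\mathcal L$ be the line bundle with $c_1(\mathcal L)=x$. The sum of the pull-backs of $\mathcal L$ by the evaluations at the points of $\mu_p$ is a $\mu_p$-equivariant bundle on $L\CP$. On the constant loops, it is the tensor product of $\mathcal L$ with the regular representation. So its equivariant Euler class $e$ restricts to $\prod_{j\in\F_p}(x+ju)=x^p-u^{p-1}x$.

Let $v$ be a generator of $H^1(B\mu_p)$. For any $S^1$-space $Y$, the Leray-Hirsch theorem gives a natural splitting $H^*_{\mu_p}(Y)=H^*_{S^1}(Y)\oplus vH^*_{S^1}(Y)$. Take for $\xi$ the first component of $e$.
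\end{proof}
\begin{proof}[Proof of Proposition~\ref{criterion odd}]
Let $g:X\rightarrow\CP$ classify $x$. A cocycle representing the generator gives a quasi-isomorphism $\Bbbk[x]\rightarrow S^*(\CP)$. Since $\Bbbk[x]$ is a free associative algebra on a cocycle, a morphism out of it is determined up to homotopy by a cohomology class. So formality identifies $S^*(g)$ with the map $\Bbbk[x]\rightarrow H^*(X)$.

By Theorem~\ref{Jones}, $(Lg)^*\xi^2$ is therefore divisible by $u^p$. Its restriction to the constant loops is
$$x^{2p}-2u^{p-1}x^{p+1}+u^{2p-2}x^2\in H^*(X)[u].$$
The coefficient of $u^{p-1}$ must vanish.
\end{proof}

\begin{proposition}\label{criterion two}
Suppose that $p=2$. Let $X$ be a simply connected space with homology of finite type, formal over $\Bbbk$. Let $x,h\in H^2(X)$ be the pull-backs of the generators by a map $g:X\rightarrow\CP\times S^2$. If the cycle $x^2[h|h]$ is a boundary in $\C(H^*(X))$, then $x^2h=0$.
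\end{proposition}
\begin{proof}
The sphere $S^2$ is formal. So $H^2(LS^2;\F_2)$ has a basis given by the cycles $h$ and $\zeta=1[h|h]$ of $\C(\F_2[h]/h^2)$. Since $Bh\neq0$ and $B\zeta=0$, the kernel of the linear form $\zeta$ is the image of $\Delta:H_1(LS^2;\F_2)\rightarrow H_2(LS^2;\F_2)$. Menichi~\cite[Section 7]{Menichi} proved that this image is not contained in the image of $s_*$. These two images are lines, so $s^*\zeta=h$.

Let $Y=\CP\times S^2$ and $P=\Bbbk[x]\otimes\Bbbk[h]/h^2$. Taking the tensor product of the two formality equivalences, we identify $H^*(LY)$ with $H^*\C(P)$. The cycle $x^2[h|h]$ then corresponds to a cross product $\theta\in H^6(LY)$ such that $s^*\theta=x^2h$.

Since $X$ is formal, $S^*(g)$ is represented by a strictly unital $A_\infty$-morphism $f:P\rightarrow H^*(X)$ with $f_1=g^*$. For degree reasons $f_2=0$, and so $f_3$ is a Hochschild cocycle. The map induced by $f$ sends $x^2[h|h]$ to
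$$x^2[h|h]+f_3(x^2,h,h)+f_3(h,x^2,h)+f_3(h,h,x^2).$$
The sum of the last three terms is the value of $f_3$ on the shuffle product of $1[x^2]$ and $1[h|h]$. This product is a boundary, because $1[x^2]=b(1[x|x])$. A cocycle with values in a symmetric bimodule vanishes on boundaries. Therefore $(Lg)^*\theta$ is the class of $x^2[h|h]$, which is zero. Restricting to the constant loops, we get $x^2h=0$.
\end{proof}

\section{The space $\M{p+4}$ is not formal in characteristic $p$.}
In this section, we state the negative half and we reduce it to two statements on the ring $H^*(\M{p+4})$.
\begin{theor}\label{negative}
Let $\Bbbk$ be a field of characteristic $p>0$. Let $X$ be a simply connected space with homology of finite type. Suppose that there is a map $X\rightarrow\M{p+4}$ which is non zero on $H^{2p+2}(-;\Bbbk)$. Then $X$ is not formal over $\Bbbk$.
\end{theor}
\begin{cor}\label{main}
Let $n\geq4$. The space $\M n$ is formal over a commutative ring if and only if $(n-4)!$ is invertible in this ring.
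\end{cor}
\begin{proof}
If $(n-4)!$ is invertible, apply Theorem~\ref{positive} and Lemma~\ref{change}. If not, the ring has a residue field of characteristic $p$ with $0<p\leq n-4$. The forgetful map $\M n\rightarrow\M{p+4}$ has a section. So by Theorem~\ref{negative}, $\M n$ is not formal over this field. Apply Lemma~\ref{change} again.
\end{proof}
Call three of the marked points $0$, $1$ and $\infty$. Denote by $I$ the set of the $d$ other ones. Let $x=D_{I\cup\{0\}}=D_{\{1,\infty\}}$.
\begin{lem}\label{key odd}
Let $p$ be odd. All the elements in the image of
$$H^{4p}_{S^1}\C(\Bbbk[x])\longrightarrow H^{4p}_{S^1}\C(H^*(\M{p+4}))$$
are divisible by $u^p$.
\end{lem}
\begin{lem}\label{key two}
Let $p=2$ and let $i,j$ be distinct elements of $I$. Let $h\in H^2(\M6)$ be the pull-back of the class of a point by the map which remembers $i,j,0,1$. Then $x^2[h|h]$ is a boundary in $\C(H^*(\M6))$.
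\end{lem}
\begin{proof}[Proof of Theorem~\ref{negative} assuming Lemmas~\ref{key odd} and~\ref{key two}]
The conclusions of both lemmas remain true after pull-back to $X$. Suppose that $X$ is formal.

If $p$ is odd, Proposition~\ref{criterion odd} gives $x^{p+1}=0$ in $H^*(X)$. But by~(\ref{top power}), $x^{p+1}$ generates $H^{2p+2}(\M{p+4})$.

If $p=2$, Proposition~\ref{criterion two} gives $x^2h=0$ in $H^*(X)$. On the divisor $x\cong\M5$, the class $h$ is a fiber of a map to $\M4$ which remembers the node. The class $\psi$ has degree $1$ on this fiber. So $x^2h$ generates $H^6(\M6)$.

In both cases, this contradicts the hypothesis.
\end{proof}

\section{A mixed complex built from boundary divisors.}
In this section, we factor the map $\C(\Bbbk[x])\rightarrow\C(H^*(\M n))$ through a mixed complex $F$ whose cohomology vanishes in high degrees. We deduce Lemmas~\ref{key odd} and~\ref{key two}. We suppose that $d\geq2$.

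Consider the following generators, which we call {\it letters}. Here $a\in\{0,1,\infty\}$, $i\in I$ and $S$ is a non empty subset of $I$.
\begin{center}
\begin{tabular}{cccc}
letter & degree & support & label\\ \hline
$x_{S,a}$ & $2$ & $S$ & $a$\\
$\omega_{i,a}$ & $1$ & $\{i\}$ & $a$\\
$h_i$ & $2$ & $\{i\}$ & $*$
\end{tabular}
\end{center}
We say that two letters {\it clash} in the following two cases:

$\bullet$ their labels are different and their supports meet,

$\bullet$ they are $x_{S,a}$ and $x_{T,a}$, and neither of $S$, $T$ contains the other.

\noindent Let $R$ be the polynomial algebra on the even letters tensored with the exterior algebra on the odd letters, divided by the $h_i^2$ and by the products of two clashing letters. Define a differential on $R$ by
$$\partial\omega_{i,a}=\sum_{S\ni i}x_{S,a}-h_i,\qquad\partial x_{S,a}=\partial h_i=0.$$
It is well defined, because a letter which clashes with $\omega_{i,a}$ annihilates each term of $\partial\omega_{i,a}$.

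By Keel's relations, there is a morphism of cochain algebras $R\rightarrow H^*(\M n)$ which sends $x_{S,a}$ to $D_{S\cup\{a\}}$, $\omega_{i,a}$ to $0$, and $h_i$ to the pull-back of the class of a point by the map which remembers $i,0,1,\infty$. We also write $x$ for the letter $x_{I,0}$. The divisors that we use are those of Hassett's space~\cite{Hassett} with three heavy points, but we will need nothing about this space.

The complex $\C(R)$ has a basis of tensors of monomials. The {\it content} of such a tensor is the multiset $\beta$ of its letters, and its {\it weight} is their number $|\beta|$. Write $b=b_0+\partial$. Both $b_0$ and $B$ preserve the content, and $\partial$ preserves the weight. Denote by $\C_\beta$ the span of the tensors of content $\beta$, equipped with $b_0$.
\begin{defin}
A {\it vertex} is a letter $x_{S,a}$ different from $x$. It is a {\it cut} of $\beta$ if it clashes with no letter of $\beta$ and if $S$ contains the support of some letter of $\beta$. Denote by $K(\beta)$ the simplicial complex whose simplices are the sets of pairwise non clashing cuts of $\beta$, including the empty set.
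\end{defin}
Let $\beta'$ be obtained from $\beta$ by replacing a letter $\omega_{i,a}$ by one of the letters of $\partial\omega_{i,a}$. The new letter contains $i$ in its support, and it clashes with every vertex which clashes with $\omega_{i,a}$. Therefore
\begin{equation}\label{monotone}
K(\beta')\subset K(\beta).
\end{equation}
Let $\sigma$ be a set of pairwise non clashing vertices. By~(\ref{monotone}), the tensors whose content $\beta$ satisfies $\sigma\notin K(\beta)$ span a mixed subcomplex of $\C(R)$. Denote by $\C^\sigma$ the quotient. We have $\C^\emptyset=\C(R)$, and a projection $\C^\sigma\rightarrow\C^\tau$ for $\sigma\subset\tau$. Let $F$ be the total complex of
$$\C^\emptyset\longrightarrow\bigoplus_{|\sigma|=1}\C^\sigma\longrightarrow\bigoplus_{|\sigma|=2}\C^\sigma\longrightarrow\cdots,$$
where the arrows are the alternating sums of the projections. It is a mixed complex graded by the weight, and it is finite dimensional in each weight. The powers of $x$ have no cut. So we have a factorization by morphisms of mixed complexes
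\begin{equation}\label{factorization}
\C(\Bbbk[x])\longrightarrow F\longrightarrow\C(R)\longrightarrow\C(H^*(\M n)).
\end{equation}
\begin{proposition}\label{vanishing}
In weight $w>d$, the cohomology of $F$ vanishes in degrees greater than $\max(w+1,2d-1)$.
\end{proposition}
\begin{proof}[Proof of Lemma~\ref{key odd} assuming Proposition~\ref{vanishing}]
The mixed complex $\C(\Bbbk[x])$ is quasi-isomorphic to $\Bbbk[x]\oplus\Bbbk[x]dx$, with $b=0$ and $B$ the de Rham differential. So $H^{4p}_{S^1}\C(\Bbbk[x])$ has the basis $u^{2p}$, $u^px^p$, $x^{2p}$. It suffices to consider the last class, which has weight $2p$.

Here $d=p+1$. By Proposition~\ref{vanishing}, $H^m(F)$ vanishes in weight $2p$ for $m\geq2p+2$. Apply~(\ref{Gysin}) for $m=4p,4p-2,\dots,2p+2$. We find that every element of weight $2p$ in $H^{4p}_{S^1}(F)$ is divisible by $u^p$. We conclude by~(\ref{factorization}).
\end{proof}
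\begin{proof}[Proof of Lemma~\ref{key two} assuming Proposition~\ref{vanishing}]
Here $d=3$. Let
$$\tilde h=\sum_{i\in S,\,j\notin S}x_{S,0}+\sum_{j\in S,\,i\notin S}x_{S,1},\qquad\eta=\omega_{i,0}+\omega_{j,0}+\omega_{i,1}+\omega_{j,1}.$$
The image of $\tilde h$ in $H^*(\M6)$ is $h$. Let $\tilde h'$ be obtained from $\tilde h$ by exchanging $i$ and $j$. Then $\tilde h\tilde h'=0$ and $\partial\eta=\tilde h+\tilde h'$. So $\tilde h^2=\partial(\tilde h\eta)$, and
$$z=1[\tilde h|\tilde h]+1[\tilde h\eta]$$
is a cycle of $\C(R)$. Since $R$ is commutative, $\C(R)$ is a differential $R$-module. The cycle $x^2z$ has weight $4$ and degree $6$, and it maps to $x^2[h|h]$. By Proposition~\ref{vanishing}, $H^6(F)$ vanishes in weight $4$. So it suffices to lift the class of $x^2z$ to $F$.

Suppose that $\sigma$ contains a vertex $x_{\{l\},a}$. We claim that $\C^\sigma$ is acyclic. Each content occurring in $\C^\sigma$ contains $\omega_{l,a}$ or $x_{\{l\},a}$, and these two letters clash with none of its letters. Filter $\C^\sigma$ so that only the part $\omega_{l,a}\mapsto x_{\{l\},a}$ of the differential remains. Fix the length of the tensor and the positions of the other letters. We obtain the part of positive weight in a tensor product of copies of the Koszul complex $\Bbbk[x_{\{l\},a}]\otimes\Lambda\omega_{l,a}$ and of its augmentation ideal. This proves the claim.

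Hence $F$ is quasi-isomorphic to its quotient $\overline F$ indexed by the $\sigma$ whose vertices have supports with at least two elements. The map $F\rightarrow\C(R)$ factors through $\overline F$. For $l\in I$, let $\sigma_l=\{x_{I\setminus\{l\},0}\}$. In $\overline F$, $\sigma_l$ is contained in no larger index, and these are the only indices containing a vertex of label $0$.

The image of $x^2z$ in $\C^\sigma$ is zero if $\sigma$ contains a vertex of label $1$ or $\infty$. In $\C^{\sigma_l}$, we have $x^2z=b(x\,\omega_{l,0}\,z)$, since all the terms of $\partial\omega_{l,0}$ except $x$ either annihilate $x$ or clash with $x_{I\setminus\{l\},0}$. So $x^2z\in\C^\emptyset$ and the elements $x\,\omega_{l,0}\,z\in\C^{\sigma_l}$ form a cycle of $\overline F$.
\end{proof}

\section{The cohomology of $F$.}
In this section, we prove Proposition~\ref{vanishing}. We first study the complexes $K(\beta)$. Then we treat separately the contents whose letters all have label $0$ and the other ones.

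Join two letters of a content $\beta$ when they clash. The connected components of this graph, with their multiplicities, are called the {\it components} of $\beta$. The following lemma is proved in the Appendix.
\begin{lem}\label{monomial}
Suppose that no component of $\beta$ is a power of a single letter $x_{S,a}$. Let $\nu$ be the number of components which contain no letter $\omega_{i,a}$. Then $H^m(\C_\beta)=0$ for $m>|\beta|+\nu$.
\end{lem}
We call the letters $x_{S,a}$ the {\it $x$-letters}. We will often use the following obvious fact: a set which is comparable to each member of a family of sets is comparable to their union.
\begin{lem}\label{cuts}
Let $\beta$ be a content.

a) Suppose that a component of $\beta$ consists of $x$-letters with the same label $a$. Let $U$ be the union of their supports. If $x_{U,a}\neq x$, then $x_{U,a}$ is a cut.

b) If $\beta$ has a cut, then it has a cut whose support is a singleton or a union of supports of $x$-letters of $\beta$.

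c) If $\beta$ has a cut, then $K(\beta)$ is contractible, unless all the letters of $\beta$ are among $x$ and the $\omega_{i,0}$.
\end{lem}
\begin{proof}
A letter which clashes with no letter of the component does not clash with $x_{U,a}$. This proves a). For b) and c), we distinguish two cases.

Case 1: the support of some cut $x_{S,a}$ contains the support of an $x$-letter of $\beta$. Such letters have label $a$. Let $U\subset S$ be the union of their supports. Then $x_{U,a}$ is a cut. Any other cut clashes with none of these letters, so it does not clash with $x_{U,a}$. Therefore $K(\beta)$ is a cone.

Case 2: otherwise. Then the support of any $x$-letter of $\beta$ with label $a$ contains the supports of all the cuts with label $a$. Let $P_a$ be the set of the $i$ such that $x_{\{i\},a}$ is a cut. The three sets $P_a$ are disjoint. If $x_{S,a}$ is a cut, then $S$ meets $P_a$, and $x_{S\cap P_a,a}$ is a cut. This gives b).

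Remove from $K(\beta)$ the cuts $x_{S,a}$ with $S\not\subset P_a$, one at a time, by increasing cardinality of $S$. When $x_{S,a}$ is removed, its link is a cone with apex $x_{S\cap P_a,a}$. So the homotopy type does not change. Choose $a$ such that $P_a\neq\emptyset$. The letter $x_{P_a,a}$ clashes with no letter of $\beta$ and with no remaining cut. If it is a vertex, the remaining complex is a cone. If it is $x$, all the letters of $\beta$ have label $0$ and all its $x$-letters have support $I$.
\end{proof}
If we forget $\partial$, the complex $F$ is the direct sum of the tensor products of $\C_\beta$ with the augmented cochain complex of $K(\beta)$. So the contents for which $K(\beta)$ is contractible can be discarded. By~(\ref{monotone}), the contents without cuts span a subcomplex.

The contents with at least one letter of label different from $0$ span a subcomplex $F'$ of $F$. Proposition~\ref{vanishing} follows from the next two lemmas.
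\begin{lem}\label{quotient}
In weight $w$, the cohomology of $F/F'$ vanishes in degrees greater than $\max(w+1,2d-2)$.
\end{lem}
\begin{lem}\label{sub}
In weight $w>d$, the cohomology of $F'$ vanishes in degrees greater than $\max(w+1,2d-1)$.
\end{lem}
\begin{proof}[Proof of Lemma~\ref{quotient}]
For a non empty subset $J$ of $I$, let
$$T_J=\Bbbk[x]\otimes\Lambda(\omega_{i,0},\,i\in J),\qquad\partial\omega_{i,0}=x.$$
This algebra is quasi-isomorphic to an exterior algebra on $|J|-1$ generators of degree $1$ and weight $1$. For such a generator $\omega$, the complex $\C(\Lambda\omega)$ is concentrated in degrees $0$ and $1$. So the degree of a non zero class in $H^*\C(T_J)$ is at most $|J|-1$, and is at most its weight.

Filter $F/F'$ by the number of $x$-letters different from $x$. The associated graded complex splits according to the multiset $\gamma$ of these letters, and in it $\partial\omega_{i,0}=x$.

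Case $\gamma=\emptyset$. Only the chains $\sigma$ of proper subsets of $I$ with label $0$ contribute. So $|\sigma|\leq d-1$. The empty chain contributes $\C(T_I)$. A chain with smallest element $S$ contributes $\C(T_I)/\C(T_{I\setminus S})$. These complexes have cohomology in degrees $\leq d-1$. So the total degree is at most $2d-2$.

Case $\gamma\neq\emptyset$. By Lemma~\ref{cuts} c), we can keep only the contents without cuts. Suppose that there is one. By Lemma~\ref{cuts} a), the supports in each component of $\gamma$ cover $I$. A proper subset which is comparable to all the supports of such a component is contained in all of them, by connectedness. It follows that $\gamma$ is connected. It has at least two distinct letters, since its supports are proper.

Let $S_0$ be the intersection of the supports in $\gamma$. The vertices of label $0$ which clash with no letter of $\gamma$ are those supported in $S_0$, and $S_0$ contains no support of $\gamma$. So a content has no cut if and only if it contains no $\omega_{i,0}$ with $i\in S_0$. By the shuffle map, our complex is quasi-isomorphic to $\C_\gamma\otimes\C(T_{I\setminus S_0})$. By Lemma~\ref{monomial}, its cohomology lies in degrees $\leq w+1$.
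\end{proof}
\begin{proof}[Proof of Lemma~\ref{sub}]
By Lemma~\ref{cuts} c), we can replace $F'$ by its subcomplex $G$ spanned by the contents without cuts. Filter $G$ by the number of $x$-letters. The associated graded complex is a direct sum of complexes $G_\gamma$, where $\gamma$ is the multiset of all the $x$-letters. In $G_\gamma$, we have $\partial\omega_{i,a}=-h_i$. Let $J$ be the union of the supports in $\gamma$ and let $L$ be the set of the labels in $\gamma$.

{\em Step 1: the indices outside $J$.} For $j\notin J$, the letters $\omega_{j,0}$, $\omega_{j,1}$, $\omega_{j,\infty}$, $h_j$ span the augmentation ideal of a cochain algebra $E$. All the products in this ideal are zero. Let $Q_L\subset\C(E)$ be the subcomplex spanned by all the contents, except the positive powers of the letters $\omega_{j,a}$ with $a\notin L$.

Let $\beta$ be a content whose $x$-letters form $\gamma$. For $j\notin J$, the vertex $x_{\{j\},a}$ is a cut exactly when $a\notin L$ and the part of $\beta$ supported on $\{j\}$ is a positive power of $\omega_{j,a}$. By Lemma~\ref{cuts} b), if $\beta$ has a cut, it has one of this form or one supported in $J$. The existence of the latter depends only on the letters supported in $J$. Moreover, if $\emptyset\neq J\neq I$ and all these letters have label $0$, then $x_{J,0}$ is a cut. So for $w>0$, the shuffle map gives a quasi-isomorphism
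\begin{equation}\label{product}
G_\gamma^J\otimes Q_L^{\otimes(d-|J|)}\longrightarrow G_\gamma.
\end{equation}
Here $G^J_\gamma$ is the part of $G_\gamma$ spanned by the contents supported in $J$ if $\gamma\neq\emptyset$, and is $\Bbbk$ if $\gamma=\emptyset$.

The algebra $E$ is quasi-isomorphic to $\Bbbk\oplus W$, where $W$ is the space of the $\sum_ar_a\omega_{j,a}$ with $\sum_ar_a=0$. The complex $\C(\Bbbk\oplus W)$ is concentrated in degrees $0$ and $1$. In weight $m\geq1$, $Q_L$ is the kernel of the surjection $\C(E)\rightarrow\bigoplus_{a\notin L}\C(\Lambda\omega_{j,a})$. So its cohomology vanishes in degrees $>2$, and $H^2(Q_L)$ is the cokernel of
$$W^{\otimes m}\longrightarrow\bigoplus_{a\notin L}\Bbbk,\qquad v_1\otimes\dots\otimes v_m\longmapsto\big(r_a(v_1)\cdots r_a(v_m)\big)_{a\notin L}.$$
If $m=1$ and $L\neq\emptyset$, this map is onto. It is also onto for $m\geq2$. Indeed, if $a,a',a''$ are the three labels, the tensor $(\omega_{j,a}-\omega_{j,a'})\otimes(\omega_{j,a}-\omega_{j,a''})^{\otimes(m-1)}$ has only one non zero coordinate, that of index $a$. Therefore $H^2(Q_L)$ is zero except when $L=\emptyset$ and $m=1$.

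Suppose that $\gamma=\emptyset$. Since $w>d$, one of the $d$ factors in~(\ref{product}) has weight at least $2$. So the cohomology of $G_\gamma$ lies in degrees $\leq2d-1$.

Suppose from now on that $\gamma\neq\emptyset$. Then the degree of a non zero class of $Q_L$ is at most its weight. It remains to show that the degree of a non zero class of $G^J_\gamma$ is at most its weight plus one.

{\em Step 2: removing the letters $h_i$.} Call $i\in J$ {\it full} if $\gamma$ has letters of all three labels whose supports contain $i$. For each $i\in J$ which is not full, choose a label $c(i)$ which is missing at $i$. Let $N\subset G^J_\gamma$ be the subcomplex spanned by the contents which contain $\omega_{i,c(i)}$ or $h_i$ for at least one such $i$.

Among the letters that can occur in $G_\gamma$, both $\omega_{i,c(i)}$ and $h_i$ annihilate exactly those whose support contains $i$. If one of the two is present, every vertex whose support contains $i$ clashes with it or with a letter of $\gamma$. Also, some letter then has a label different from $0$. So exchanging $\omega_{i,c(i)}$ and $h_i$ at one place of a basis tensor of $N$ gives again a basis tensor of $N$. Filter $N$ so that only the parts $\omega_{i,c(i)}\mapsto-h_i$ of the differential remain. We obtain a direct sum of non empty tensor products of acyclic two-term complexes. Hence $N$ is acyclic.

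{\em Step 3: counting the components.} Let $\beta$ be a content occurring in $G^J_\gamma/N$. It has no cut, it has a letter of label different from $0$, and it contains $h_i$ only if $i$ is full.

No component of $\beta$ consists of $x$-letters with a single label. Otherwise, by Lemma~\ref{cuts} a), this label would be $0$ and the supports would cover $I$. Then a letter of another label would belong to this component.

So a component without letters $\omega_{i,a}$ contains $x$-letters of at least two labels. Suppose that there are two such components. Since there are only three labels, both contain $x$-letters of some label $a$. By connectedness, we can choose $x_{S,a}$ in the first and $x_{T,a}$ in the second, each clashing with a letter of another label. These two letters do not clash, so we may suppose that $S\subset T$. A letter of another label which clashes with $x_{S,a}$ then clashes with $x_{T,a}$. So the two components coincide.

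Thus Lemma~\ref{monomial} applies with $\nu\leq1$, and $H^m(\C_\beta)=0$ for $m>|\beta|+1$. The complex $G^J_\gamma/N$ is filtered by such complexes $\C_\beta$. This completes the proof.
\end{proof}

\section{The loop spaces of $\M n$.}
In this section, we show that the failure of formality is visible on the loop spaces. Recall that $\Bbbk$ is a field of characteristic $p>0$. Write $X=\M n$ and $A=H^*(X;\Bbbk)$.
\begin{cor}\label{based}
The chain algebra $S_*(\Omega X;\Bbbk)$ is formal if and only if $n\leq p+3$.
\end{cor}
\begin{proof}
The algebra $(TV\otimes\Bbbk,D)$ is the minimal Adams model of $S_*(\Omega X;\Bbbk)$. Since $A$ is Koszul~\cite{Dotsenko}, $(TV\otimes\Bbbk,D_0)$ is quasi-isomorphic to its homology $A^!$, and in $A^!$ the degree is equal to the word length. So the spectral sequence of the filtration by word length collapses, and $H_*(\Omega X;\Bbbk)\cong A^!$ as algebras. By uniqueness of minimal models, $S_*(\Omega X;\Bbbk)$ is formal if and only if $D$ is conjugate to $D_0$. This holds for $n\leq p+3$ by the proof of Theorem~\ref{positive}, and it fails otherwise by Corollary~\ref{main}.
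\end{proof}
Denote by $\mathbb H_*(LX)=H_{*+2d}(LX)$ the Chas-Sullivan algebra~\cite{CS}. By~\cite{CJ,Moriya}, there is an isomorphism of algebras $\mathbb H_{-*}(LX)\cong HH^*(S^*(X);S^*(X))$.
\begin{cor}\label{free}
If $n\leq p+3$, the algebras $\mathbb H_{-*}(LX;\Bbbk)$ and $HH^*(A;A)$ are isomorphic. If $n\geq p+4$, then for $m=2d-2p-1$,
$$\dim\mathbb H_{-m}(LX;\Bbbk)<\dim HH^m(A;A).$$
\end{cor}
\begin{proof}
The first statement follows from formality.

Let $n=p+4$, so that $m=1$. By Lemma~\ref{Galois} and~(\ref{Euler}), we can suppose that $D=D_0+D_{p-1}$ over $\Bbbk$. If $D_{p-1}$ were of the form $[D_0,G]$, we could remove it as in the proof of Theorem~\ref{positive}, and $X$ would be formal. So $D_{p-1}$ defines a non zero class in $HH^2(A;A)$. The derivation $E_0$ defines a class in $HH^1(A;A)$, and $[E_0,D]=-D_{p-1}$. Therefore the spectral sequence from $HH^*(A;A)$ to $HH^*(S^*(X);S^*(X))$ has a non zero differential starting in degree $1$. This gives the inequality.

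For any $n$, Poincar\'e duality shows that $HH^m(A;A)$ is dual to $H^{2d-m}\C(A)$. So the inequality says that $\dim H^{2p+1}(LX)<\dim H^{2p+1}\C(A)$. The spectral sequence from $H^*\C(A)$ to $H^*(LX)$ is natural in $X$, and $\M{p+4}$ is a retract of $\M n$. So the case $n=p+4$ implies the general case.
\end{proof}

\section{Appendix: Hochschild homology of monomial algebras.}
The goal of this section is to prove Lemma~\ref{monomial}. We forget the differential of $R$. For a set $L$ of letters, denote by $R_L$ the quotient of $R$ by the ideal generated by $L$. Denote by $HH_m(R;R_L)_\beta$ the part of content $\beta$ of the Hochschild homology, where $m$ is now the length of the tensors.
\begin{lem}\label{rotation}
Suppose that each component of $\beta$ contains a letter of $L$. Then $HH_m(R;R_L)_\beta=0$ for $m\neq|\beta|$.
\end{lem}
\begin{proof}
Consider the words in the letters, up to the exchange of two adjacent letters which do not clash. Call a word {\it reduced} if none of its representatives contains two equal adjacent $x$-letters. The algebra $R$ has quadratic monomial relations, so it is Koszul~\cite{Froberg}, and its Koszul dual has the reduced words as a basis. Therefore $HH_*(R;R_L)$ is the homology of the Koszul complex. This complex has as basis the $c\otimes w$, where $c$ is a non zero monomial of $R_L$ and $w$ is a reduced word of length $m$. Its differential is
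$$c\otimes w\longmapsto\sum_{w=gw'}\pm\,cg\otimes w'+\sum_{w=w'g}\pm\,gc\otimes w'.$$
To $c\otimes w$, associate the word $v=cw$. The first sum preserves $v$. Each non zero term of the second sum moves a letter $g\notin L$ from the end of $v$ to its beginning.

No non empty sequence of such moves returns to its starting word. Indeed, suppose that $g$ is moved in such a sequence and that $f$ is a letter of $\beta$ which clashes with $g$. If $f$ is never moved, the number of occurrences of $g$ before the first $f$ increases strictly. So $f$ is moved too. Then all the letters in the component of $g$ are moved, including a letter of $L$. This is impossible.

So we can filter the complex in such a way that only the first sum remains. The graded piece of a word $v$ is spanned by the factorizations $v=cw$. The letters with which $v$ can begin do not clash with each other, and the letters of $c$ are among them.

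Suppose that $v$ can begin with a letter $g\notin L$. Let $\mu$ be the largest integer such that $v$ can begin with $g^\mu$. If $g$ is an $x$-letter, its exponent in $c$ is $\mu-1$ or $\mu$, because $w$ is reduced. If not, $g^2=0$ and its exponent is $0$ or $1$. In both cases, moving one $g$ from $w$ to $c$ is a bijection from the factorizations with the lower exponent to those with the higher exponent. So the graded piece is the cone of an isomorphism, and it is acyclic.

If $v$ can begin only with letters of $L$, then $c=1$ and $m=|\beta|$.
\end{proof}
\begin{proof}[Proof of Lemma~\ref{monomial}]
By the shuffle map, $\C_\beta$ is quasi-isomorphic to the tensor product of the complexes of its components. So we can suppose that $\beta$ is connected.

Choose a letter $g$ of $\beta$. Let $N$ be the set of the letters $f$ such that $fg=0$. We have the short exact sequence of bimodules
$$0\longrightarrow R_N\buildrel{g}\over\longrightarrow R\longrightarrow R_{\{g\}}\longrightarrow0.$$
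Let $\beta'$ be obtained from $\beta$ by removing one occurrence of $g$. Since $\beta$ is connected and is not a power of an $x$-letter, each component of $\beta'$ contains a letter of $N$. Apply Lemma~\ref{rotation} to $HH_*(R;R_N)_{\beta'}$ and to $HH_*(R;R_{\{g\}})_\beta$. We obtain that $HH_m(R;R)_\beta=0$ for $m<|\beta|-1$.

Let $k$ be the number of odd letters of $\beta$. A tensor of content $\beta$ and length $m$ has degree $2|\beta|-k-m$. So the cohomology of $\C_\beta$ lies in degrees $\leq|\beta|+1-k$.
\end{proof}

\end{document}
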